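# The standard conjectures for hyper-Kähler varieties with b₂ ≥ 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lefschetz standard conjecture for every projective hyper-Kähler manifold with $b_2\ge5$, with no assumption on its deformation type. We construct correspondences from moduli of sheaves which act on $H^2$ as reflections, extending those studied by Nikulin on K3 surfaces. It follows that all rational Hodge isometries between projective manifolds of type OG6, or of type OG10, are algebraic.

## Introduction

Hyper-Kähler means compact irreducible holomorphic symplectic. For a smooth complex projective variety $W$ of dimension $2n$, Grothendieck's Lefschetz standard conjecture $B(W)$ is equivalent to the following statement [Kl]: for every $i\le 2n$, some algebraic cycle induces an isomorphism $H^{4n-i}(W,\mathbb Q)\to H^i(W,\mathbb Q)$.

**Previous results.** For hyper-Kähler varieties the conjecture has been proved one deformation type at a time:

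- for $K3^{[n]}$ type, by Charles–Markman [CM];
- for OG10 type, by Hartlieb–Shah [HS];
- for generalized Kummer type, by Foster [Fo] together with Donovan–Wang–Zhang [DWZ].

For OG6 type it was known on special subfamilies (see [FF]).

Rational Hodge isometries of $H^2$ are known to be algebraic for K3 surfaces [Bu, Hu2], for $K3^{[n]}$ type [Ma2] and for Kummer type [Va]. Certain cyclic isometries in type OG10 are treated in [HS, §6.2].

**New results.**

**Theorem A.** *The Lefschetz standard conjecture holds for every projective hyper-Kähler manifold with $b_2\ge5$.*

Consequently the Künneth projectors of such a manifold are algebraic, and homological and numerical equivalence agree on all its powers. The theorem covers OG6, the remaining known type, and uses no classification. We do not treat $b_2=3,4$, where no example is known.

**Theorem B.** *Fix a deformation type with $b_2\ge5$, and identify second cohomology groups with a lattice $\Lambda$ by parallel transport. There is a subgroup $\mathcal G\subset O(\Lambda_{\mathbb Q})$ of index at most two such that every rational Hodge isometry in $\mathcal G$ between projective members is algebraic. For OG6 and OG10, $\mathcal G=O(\Lambda_{\mathbb Q})$.*

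Both rest on the following construction.

**Theorem C.** *Every deformation type with $b_2\ge5$ contains projective manifolds $Y_1,Y_2$ with an equivalence $D^b(Y_1)\simeq D^b(Y_2)$ whose kernel is a vector bundle.*

**Method and credit.** Nikulin [Ni] observed that on a K3 surface the moduli spaces with Tyurin's Mukai vectors $(\pm H^2/2,H,\pm1)$ reproduce the surface and act by reflections, and that reflections generate the rational orthogonal group. Our analogue of Tyurin's sheaves is a semi-homogeneous bundle with $\chi=1$ on a Lagrangian fibre. Its moduli space is fine and has a component birational to the original manifold.

As in [KK, HS], we compose the correspondences from two transverse fibrations. The construction in [HS] needs a Poincaré sheaf on the singular fibres. We avoid analysing those fibres by deforming to a quantization of the manifold, where the Bridgeland–Maciocia argument [BM] applies. Quantizations constrain Chern characters in a related way in [MSY]. The passage from Theorem C to Theorem A follows ideas of Markman [Ma2].

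We use the recent proof of the SYZ conjecture [EM, OAI] only in Lemma 1.1. Throughout, the dimension is $2n\ge4$, and cohomology is rational unless stated otherwise. The *slope* of a perfect complex of nonzero rank is $c_1/\mathrm{rank}$.

## 1. Preliminaries

Let $q$ be the Beauville–Bogomolov form and $\sigma$ the symplectic form. Extend $q$ to $\widetilde H=\mathbb Q\alpha\oplus H^2\oplus\mathbb Q\beta$, with $\alpha,\beta$ spanning an orthogonal hyperbolic plane. We use the following facts (see [Ta]).

The Looijenga–Lunts–Verbitsky algebra $\mathfrak{so}(\widetilde H)=\bigwedge^2\widetilde H$ acts on $H^*$. Cup product with $x\in H^2$ is $\beta\wedge x$, and the grading operator is proportional to $\alpha\wedge\beta$. The subalgebra $SH$ generated by $H^2$ is the irreducible summand of $\mathrm{Sym}^n\widetilde H$ spanned by powers of isotropic vectors. The orthogonal projection $H^*\to SH$ is equivariant.

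Call a projective hyper-Kähler manifold *round* if its ample cone is the whole positive cone of $NS_{\mathbb R}$. Effective classes pair nonnegatively with ample ones, so on a round manifold every big class is ample.

**Lemma 1.1** (cf. [KV])**.** *Each deformation type with $b_2\ge5$ contains a round $X$ of Picard rank two with two Lagrangian fibrations, whose rational transcendental Hodge structure $T$ has endomorphism ring $\mathbb Q$.*

*Proof.* By Meyer's theorem, $\Lambda$ has a primitive isotropic vector $u$. For a large prime $p$, the reduction of $u$ lies in a totally isotropic plane of $\Lambda/p$. Lift a basis of this plane to $u,u'$ with $q(u,u')\ne0$. The saturation of $\langle u,u'\rangle$ has signature $(1,1)$, and $q$ is divisible by $p$ on it.

Let $X$ be very general with this Néron–Severi lattice. The primitive classes defining walls of the ample cone have bounded negative square [AV], so $X$ is round when $p$ is large. The two boundary rays are nef, rational and isotropic. They define Lagrangian fibrations by [EM, Theorem 1.2] or [OAI]. ∎

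Fix this $X$, with fibrations $\pi_i:X\to B_i$. Choose projective embeddings of the $B_i$ such that, with $f_i=\pi_i^*\mathcal O(1)$, the class $H=f_1+f_2$ is very ample. Put $d=\int f_1^nf_2^n$.

**Lemma 1.2.** *A birational map from a round manifold $W$ to a projective $K$-trivial variety $W'$ with canonical singularities is an isomorphism. In a smooth projective family with a round fibre, the very general fibre is round.*

*Proof.* The map is crepant and $W$ is terminal, so its inverse contracts no divisor. The pullback of an ample divisor on $W'$ therefore has the same section ring. It is big, hence ample, which proves the first claim. For the second, a positive class on the very general fibre specializes to an ample class. ∎

## 2. Sheaves with Euler characteristic one

We work with $\pi_1$. The case of $\pi_2$ is symmetric.

The smooth fibres form a torsor $X^\circ\to B^\circ$ under an abelian scheme $P$, and $f_2$ gives a polarization $\phi:P\to\widehat P$. For sufficiently divisible $r>1$, the homomorphism $r\phi^{-1}$ comes from a relatively ample line bundle on $\widehat P$. Let $V$ be the dual of its Fourier–Mukai transform. By [Mu], on each smooth fibre $A$ this is a simple, projectively flat bundle with
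$$\text{slope } f_2/r,\qquad \text{rank } \rho=\frac{n!\,r^n}{f_2^n\cdot A},\qquad \chi(V(kH))=(1+rk)^n .$$
The pullback of $V$ by the difference map $X^\circ\times_{B^\circ}X^\circ\to P$ is the kernel of an equivalence. Indeed, on each fibre this functor is Fourier conjugate to tensoring with a line bundle, up to shift.

Let $M$ be the moduli space of $H$-semistable sheaves on $X$ with Hilbert polynomial $(1+rk)^n$ and $\mathrm{ch}_n\cdot f_1H^{n-1}=0$. Since $\chi=1$, all these sheaves are stable and there is a universal sheaf $\mathcal E$.

Each sheaf is supported over one point of $B_1$. Local functions on $B_1$ act on a family of simple sheaves as functions on its parameter space. This defines a morphism $\tau:M\to B_1$ with
$$\mathcal E\otimes f_1\cong\mathcal E\otimes f,\qquad f:=\tau^*\mathcal O(1).\tag{1}$$

The translates of $V$ give an injective unramified map $X^\circ\to M$. Along its image,
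$$\dim\mathrm{Ext}^1_X(V,V)\le h^1(\mathcal End\,V)+n\,h^0(\mathcal End\,V)=2n.$$
So it is an open immersion, and we denote the image by $M^\circ$.

Let $p:M\times X\to M$ be the projection, and let $g(k)\in N^1(M)_{\mathbb Q}$ be the slope of $Rp_*\mathcal E(kf_2)$. Since $(1+rk)^ng(k)$ is a polynomial of degree at most $n$, we can write
$$g(k)=g_0-g_1/k+O(k^{-2}).$$
The classes $g_0-g(k)$ and $g_1$ do not depend on the choice of $\mathcal E$.

**Lemma 2.1.** *There are integers $c,b_0$ such that:*

*(a) $g_0-g(b)+af$ is ample for all integers $b\ge b_0$ and rational $a>c$;*

*(b) $g_1+cf$ is nef, and is ample on the fibres of $M^\circ\to B^\circ$.*

*Proof.* We use three facts from [AK, §§4, 7], valid for a fixed Hilbert polynomial and $k_1\gg k_0\gg0$.

1. A semistable sheaf $F$ gives a semistable Kronecker module $H^0(F(k_0H))\otimes H^0((k_1-k_0)H)\to H^0(F(k_1H))$.
2. The slope of $p_*\mathcal E(k_1H)$ minus that of $p_*\mathcal E(k_0H)$ is ample.
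3. If a family $V_0\otimes\mathbb C^m\to V_1$ of Kronecker modules on a smooth projective curve has a semistable member, then $\mu(V_0)\le\mu(V_1)$, because some semi-invariant is nonzero.

(a) The ring $\bigoplus_{i,j\ge0}H^0(if_1+jf_2)$ is finite over the bihomogeneous coordinate ring of the two ambient projective spaces. Choose $c$ bounding the degrees of its generators. For all $j\ge c$, the spaces $H^0(jH)$ and $H^0(cf_1+jf_2)$ then have the same restriction to each fibre of $\pi_1$.

By facts 1 and 3 and formula (1), the class $g(k)+cf-g(b)$ is nef for $b\ge b_0$ and $k\gg b$. Letting $k\to\infty$ shows that $g_0-g(b)+cf$ is nef for all $b\ge b_0$.

By fact 2, $g(k)-g(b)+(k-b)f$ is ample. Adding the nef class $g_0-g(k)+cf$ shows that $g_0-g(b)+a'f$ is ample for some $a'$. Convexity gives (a).

(b) By the restriction theorem for pure sheaves [Pa], each sheaf in $M$ restricts to a semistable one-dimensional sheaf on a general complete intersection of suitable degrees $m_1,\dots,m_{n-1}$. The intermediate restrictions are pure. By openness and quasi-compactness, finitely many tuples $(m_i)$ suffice for all of $M$.

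Let $D\to M$ be a smooth projective curve, and take a tuple that works at one of its points. For general hypersurfaces the successive restrictions are flat over $D$. Indeed, at each stage all but finitely many members are pure of positive dimension, and containing a component of the support of such a member imposes at least two conditions on a hypersurface. So a general hypersurface avoids the associated points of every member.

Put $s=k+1/r$. By (1),
$$c_1(Rp_*\mathcal E(kH))=r^n\big(s^{n+1}f+s^n(g_0-f/r)-s^{n-1}g_1+\cdots\big).$$
Restriction applies $n-1$ difference operators to this polynomial and to the rank $r^ns^n$. The resulting slope is
$$g_0-\frac{g_1}{n\,(s-\frac12\sum m_i)}+(\text{a multiple of }f).$$
Choose $k_1\gg k_0\gg0$, depending only on the tuple, so that fact 1 applies and the Koszul terms have no higher cohomology. Fact 3 gives $(g_1+c'f)\cdot D\ge0$, with $c'$ depending only on the tuple. Enlarging $c$ proves nefness.

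On a fibre of $M^\circ$, Riemann–Roch gives $g(k)=kf_2/(1+rk)$. Hence $g_1=f_2/r^2$ is ample there. ∎

## 3. Quantization

Choose sufficiently divisible $r_1,r_2$ with the same prime divisors, including those of $d$. Their ratio can be any positive rational number. Section 2 gives $(M_i,\mathcal E_i)$ for $i=1,2$. Choose an integer $b$ exceeding the constants of Lemma 2.1 for both, and put
$$E_1=\mathcal E_1(bf_2),\qquad E_2=\mathcal E_2(bf_1)^\vee[n],\qquad \theta=(b+\tfrac1{r_1})f_2-(b+\tfrac1{r_2})f_1 .$$
Duals are derived. For $y\in M_i^\circ$, the object $E_{i,y}$ is a projectively flat bundle of slope $\theta|_A$ on a smooth fibre $A$ of $\pi_i$.

Let $R=\mathbb C[[t]]$ and $R_j=R/t^{j+1}$. A quantization $\mathcal A$ of $\mathcal O_X$ over $R$ has a period $\sigma+t\omega_1+t^2\omega_2+\cdots$. We need two results.

- The $F^1$-components of the $\omega_j$ can be prescribed arbitrarily [BK, Theorem 1.8].
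- Let $A$ be a smooth projective Lagrangian with $\omega_j|_A=0$ for $j\ge2$. A projectively flat bundle on $A$ of slope $\frac12K_A+\omega_1|_A$ lifts to an $R$-flat $\mathcal A$-module [BC; see also BGKP]. This fixes our sign convention for $\omega_1$.

Choose $\mathcal A$ with $\omega_1\in\theta+\mathbb C\bar\sigma$ and $\omega_j\in\mathbb C\bar\sigma$ for $j\ge2$. Since $\bar\sigma$ vanishes on Lagrangians, **every $E_{i,y}$ with $y\in M_i^\circ$ lifts to $\mathcal A$.**

Let $\mathcal C_j$ be the dg category of perfect complexes over $\mathcal A\otimes R_j$.

**Lemma 3.1.** *The $\mathcal C_j$ are smooth and proper over $R_j$, compatibly with base change. Their Serre functors are compatibly isomorphic to $[2n]$.*

*Proof.* We use a device from [LV]. Regard a generator $G$ of $D^b(X)$ as a perfect $\mathcal A$-complex, and put $G_j=G\otimes_R^LR_j$. Then $G_0$ is the fibre of a map $G\to G[2]$. This map is nilpotent, so $G_0$ also generates $D^b(X)$.

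The assertions that $G_j$ generates $\mathcal C_j$, and that its endomorphism algebra is smooth and proper, can be checked modulo the nilpotent ideal $(t)$. The obstructions to lifting the isomorphism between $[2n]$ and the Serre bimodule lie in $HH^1(X)=H^1(\mathcal O_X)\oplus H^0(T_X)=0$. ∎

A *family* over a flat projective $R$-scheme $S$ means a compatible system of objects of $\mathcal C_j\otimes\mathrm{Perf}(S\otimes R_j)$. By Grothendieck existence, $R\mathrm{Hom}$ between families over $S$ and $S'$ is a perfect complex on $S\times_RS'$.

**Proposition 3.2.** *There is a flat projective $R$-scheme $\mathcal M_i$, with geometrically integral generic fibre, carrying a family that extends $E_i$. Its special fibre is a closed subscheme of $M_i$ containing $M_i^\circ$, and it is smooth over $R$ along $M_i^\circ$. Distinct points over finite extensions of $R$ give non-isomorphic objects.*

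*Proof.* Take $i=1$. The simple objects without negative self-extensions of a smooth proper dg category form a $\mathbb G_m$-gerbe over an algebraic space [TV, Corollary 3.22]. The open subspace $M_1$ for $\mathcal C_0$ therefore extends to a formal scheme over $R$.

Fix a lift $G$ of some $E_{2,y}$ with $y\in M_2^\circ$. Applying $R\mathrm{Hom}(\mathcal A,-)$ and $R\mathrm{Hom}(G,-)$ to the universal object gives complexes of ranks
$$(1+r_1b)^n\qquad\text{and}\qquad\pm\rho_1\rho_2(A_1\cdot A_2),$$
where $A_i$ is a smooth fibre of $\pi_i$. These ranks are coprime. A product of powers of the two determinants has weight one, and so trivializes the gerbes compatibly.

On $M_1$ the two slopes are $g(b)$ and $g_0+(b+1/r_2)f$. The second minus the first is a class $\lambda$ which is ample by Lemma 2.1(a). Hence the formal scheme is the completion of a projective $R$-scheme.

Every closed point of the smooth scheme $M_1^\circ$ lifts to an $R$-point, so this $R$-scheme is smooth along $M_1^\circ$. Take its reduced irreducible component containing $M_1^\circ$. For $i=2$, dualize, which replaces $\mathcal A$ by its opposite algebra. ∎

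Until the end of Section 5 we take $i=1$ and drop the index. The same duality handles $i=2$.

Let $\Bbbk$ be the algebraic closure of $\mathbb C((t))$. Let $Z\to\mathcal M_\Bbbk$ be a resolution which is an isomorphism over the smooth locus. Points and cycles of $Z$ specialize to $M$, and we write $\mathrm{sp}$ for this.

Any finite collection of our schemes, cycles and perfect complexes descends to a finitely generated $\mathbb C$-subalgebra of a finite extension of $R$. In its spectrum, choose a curve through the point $t=0$ and a very general point, and normalize it. We obtain a complex one-parameter family with the same special fibre, whose very general fibre is abstractly isomorphic to the fibre over $\Bbbk$. We call this *spreading out*. In this way we regard $Z$ as a complex variety with a continuous specialization map to $M$, compatible with cycles and Chern characters.

## 4. A nef and big class

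Numerical and homological equivalence agree for curves. So there is a class $\ell\in N^1(Z)_{\mathbb Q}$ with
$$\ell\cdot C=f\cdot\mathrm{sp}(C)$$
for every curve $C$. It is nef. The specialization of an irreducible curve is connected, so
$$\ell\cdot C=0\iff\tau\circ\mathrm{sp}\text{ is constant on }C(\Bbbk).\tag{2}$$

The next lemma is where noncommutativity enters.

**Lemma 4.1.** *There is a constant $c'$ with $g_1\cdot\mathrm{sp}(C)\le c'\,\ell\cdot C$ for all curves $C\subset Z$.*

*Proof.* If an object of $D^b(X)$ lifts to $\mathcal C_1$, then the class of $\mathcal A/t^2$ in $HH^2(X)$ acts on it by zero [Lo]. This class therefore annihilates its Mukai vector $v=\mathrm{ch}\sqrt{\mathrm{td}}$ (see [Be, §3]). On cohomology it acts as $\kappa\wedge\bar\sigma$ for some $\kappa\in\widetilde H^{1,1}$ [Ta]. Its bivector component is nonzero, which means that $q(\kappa,\beta)\ne0$.

For $y\in M^\circ$, the vector $v(E_y)$ is a nonzero multiple of $e^\theta f_1^n=w^n$, where $w=f_1+q(\theta,f_1)\beta$. Since $E_y$ lifts, $q(\kappa,w)=0$.

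*Claim. A rational class $v\in SH$ killed by $\kappa\wedge\bar\sigma$ and by $f_1$ is a multiple of $w^n$.*

Consider the subspace $\{x\in w^\perp:(x\wedge w)v=0\}$, which is defined over $\mathbb Q$. It contains $w$ and $\beta$. The commutator $[\kappa\wedge\bar\sigma,\beta\wedge w]$ is a nonzero multiple of $\bar\sigma\wedge w$, so the subspace contains $\bar\sigma$, and hence $T$. The commutator $[\kappa\wedge\bar\sigma,\sigma\wedge w]$ shows that it contains $\kappa$. As $X$ has Picard rank two, these vectors span $w^\perp$. Thus $v$ is killed by the nilradical $w^\perp\wedge w$, whose invariants in $SH$ are the multiples of $w^n$. This proves the claim.

Let $\varphi:H_*(M)\to H^*(X)$ be slant product with $\mathrm{ch}(E)\sqrt{\mathrm{td}_X}$, and put $\gamma=\mathrm{sp}(C)$. Restrict the family to a model of $C$ over a finite extension $R'$, and push it forward to $\operatorname{Spec}R$. The reduction of the resulting object has Mukai vector $[R':R]\varphi(\gamma)$ modulo $w^n$. So $\kappa\wedge\bar\sigma$ kills $\varphi(\gamma)$. By (1),
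$$f_1\varphi(\gamma)=(\ell\cdot C)\,v(E_y).\tag{3}$$
Apply the claim to linear combinations of two curves. It shows that the projection of $\varphi(\gamma)$ to $SH/\mathbb Qw^n$ equals $\ell\cdot C$ times a fixed vector.

The components of $\varphi(\gamma)$ have dimension at most $n+1$, and the component of dimension $n+1$ is an effective cycle $\Theta$. Riemann–Roch and the definition of $g_1$ give
$$g_1\cdot\gamma=\int_X\varphi(\gamma)\,u+c''\int_\Theta c_2(X)f_2^{n-1}.$$
Here $c''$ is a constant, and $u$ is a fixed combination of $f_2^n$ and $f_2^{n-1}$ with $\int v(E_y)u=0$.

Since $u\in SH$, the first term is a fixed multiple of $\ell\cdot C$. The second is bounded by a constant times $\Theta\cdot H^{n+1}$, which is a fixed multiple of $\ell\cdot C$ by (3). ∎

**Proposition 4.2.** *The class $\ell$ is big.*

*Proof.* Take $y\in Z$ specializing to $y_0\in M^\circ$, and put $L=g_1+(c+1)f$. There is $\epsilon>0$ with $L\cdot D\ge\epsilon\,\mathrm{mult}_{y_0}D$ for every irreducible curve $D\subset M$. For curves in the fibre through $y_0$, this follows from the ampleness in Lemma 2.1(b). For the others, use the nefness of $g_1+cf$ and $f\cdot D\ge\mathrm{mult}_{y_0}D$.

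Multiplicity does not drop under specialization, so
$$\epsilon\,\mathrm{mult}_yC\le L\cdot\mathrm{sp}(C)\le(c'+c+1)\,\ell\cdot C .$$
Thus $\ell$ has positive Seshadri constant at $y$, and $\ell^{2n}>0$. ∎

## 5. The generic moduli space is hyper-Kähler

Let $K=R\mathrm{Hom}(E,E)$ on $Z\times Z$, and let $\Gamma$ be its support. By semicontinuity from the special fibre, $K$ has Tor-amplitude in $[0,2n]$, and
$$(y,y')\in\Gamma\ \Longrightarrow\ \tau(\mathrm{sp}\,y)=\tau(\mathrm{sp}\,y').\tag{4}$$

A nonzero map $E_y\to E_{y'}$ can be rescaled to have nonzero reduction. By stability the reduction is an isomorphism, and hence so is the map. Therefore $H^0(K_{y,y'})$ is $\Bbbk$ if $y,y'$ have the same image in $\mathcal M_\Bbbk$, and is zero otherwise. By Serre duality the same holds for $H^{2n}$.

The identity of $E$ gives a map $\varepsilon:K^\vee\to\mathcal O_\Delta$. By the equivalence in Section 2 and Nakayama's lemma, it is an isomorphism at pairs specializing into $M^\circ\times M^\circ$.

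Let $U\subset Z$ be the complement of the augmented base locus of $\ell$. It is dense, and it meets no curve of $\ell$-degree zero.

**Lemma 5.1.** *The map $\varepsilon$ is an isomorphism on $U\times U$.*

*Proof.* By (2) and (4), $\Gamma\cap(U\times U)$ has finite fibres over $U$, so its dimension is at most $2n$.

The intersection theorem (see [BM, §5]) says that every component of the support of a perfect complex with Tor-amplitude of length $m$ has codimension at most $m$. At pairs with distinct images in $\mathcal M_\Bbbk$ the amplitude lies in $[1,2n-1]$, so no such pair lies in $\Gamma\cap(U\times U)$. The remaining off-diagonal pairs form a set of dimension less than $2n$, because $U\to\mathcal M_\Bbbk$ is birational and quasi-finite. Applying the theorem again gives $\Gamma\cap(U\times U)=\Delta_U$.

The codimension of the support now equals the length of the complex. So $K^\vee$ is a Cohen–Macaulay sheaf on $U\times U$. The map $\varepsilon$ is surjective and generically injective, hence an isomorphism. ∎

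**Proposition 5.2.** *After replacing $Z$ by a higher resolution, there is a birational morphism $\nu:Z\to Y$ with $\ell=\nu^*h$ and $h$ ample. Here $Y$ is the very general fibre of a smooth projective family with special fibre $X$.*

*Proof.* By Serre duality, $K^\vee$ is the transpose of $K[2n]$. Composing the transposed dual of $\varepsilon$ with $\varepsilon$ gives
$$\Delta_*\omega_Z^{-1}\to K^\vee\to\mathcal O_\Delta .$$
This is a canonical form on $Z$ with no zero on $U$. By Nakamaye's theorem, its divisor $D$ satisfies $D\cdot\ell^{2n-1}=0$.

Take $m$ so that $m\ell/(4n+1)$ is Cartier. Since $\ell$ is nef and big, we can run a terminating $(K_Z+m\ell)$-minimal model program [BCHM]. By the bound on lengths of extremal rays, every step is $K$-negative and $\ell$-trivial. We reach a terminal variety $Y$ on which $\ell$ descends to a nef and big class $h$. Moreover $K_Y\sim D_Y\ge0$, the class $h'=h+D_Y/m$ is nef, and $D_Y\cdot h^{2n-1}=0$.

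We have $h'^{2n}\ge h^{2n}=h'\cdot h^{2n-1}$, so equality holds in the Khovanskii–Teissier inequality. For nef and big classes this forces proportionality [BFJ, Theorem D]. Hence $h'\equiv h$ and $D_Y=0$.

Now spread out $\mathcal M$. Its generic fibre is birational to a $K$-trivial terminal variety. Its special fibre has a component of multiplicity one which is birational to $X$, and hence not uniruled. In this situation [KLSV, Theorem 1.1], whose proof is local on the base, gives a projective birational model after finite base change. The special fibre of that model is $K$-trivial, has canonical singularities, and is birational to $X$.

By Lemma 1.2 this fibre is $X$. The very general fibre is therefore smooth and round, and by Lemma 1.2 again it is $Y$. In particular $h$ is ample. Finally, pass to a common resolution of $Z$ and $Y$. ∎

**Proposition 5.3.** *The morphism $Z\to\mathcal M_\Bbbk$ factors through $Y$.*

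*Proof.* By (2), the function $\tau\circ\mathrm{sp}$ descends to $Y(\Bbbk)$ and is nonconstant on every curve of $Y$. By (4), the set $(\nu\times\nu)(\Gamma)$ is then finite over each factor. By Lemma 5.1, its only component of dimension $2n$ is the diagonal. Since $\mathrm{ch}(K)$ is represented by cycles on $\Gamma$,
$$(\nu\times\nu)_*\mathrm{ch}(K)=[\Delta_Y]+(\text{cycles of smaller dimension}).\tag{5}$$
This class defines a nondegenerate bilinear form on $H^*(Y)$.

Write $\varphi$ also for the map $H^*(Z)\to H^*(X)$ obtained by Poincaré duality and specialization. Define $\varphi^\vee$ in the same way from $E^\vee$. Riemann–Roch on the special fibre gives, up to the usual signs,
$$\int_{Z\times Z}\mathrm{ch}(K)\,(x\boxtimes x')=\int_X\varphi^\vee(x)\,\varphi(x').\tag{6}$$
By (5), the map $\varphi^\vee\nu^*:H^*(Y)\to H^*(X)$ is injective. **It is therefore bijective, because $Y$ and $X$ have the same Betti numbers.**

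Let $C$ be a curve contracted by $\nu$. Then $\Gamma\cap(Z\times C)$ has finite image in the first copy of $Y$. So for $x\in\nu^*H^*(Y)$ and $x'=[C]$, the left side of (6) is a fixed multiple of the degree-zero part of $x$. For $x'=[\mathrm{pt}]$ it equals that degree-zero part. Bijectivity gives $\varphi[C]\in\mathbb Q\,\varphi[\mathrm{pt}]$.

The ample class $\lambda$ of Proposition 3.2 is a difference of two slopes. Hence $\lambda\cdot C=\int\varphi[C]\,u$ for a class $u$ with $\int\varphi[\mathrm{pt}]\,u=0$. Thus $\lambda\cdot C=0$, and $C$ is contracted in $\mathcal M_\Bbbk$. The rigidity lemma completes the proof. ∎

We may now take $Z=Y$. Then $U=Y$, and Lemma 5.1 gives
$$\varepsilon:K^\vee\xrightarrow{\ \sim\ }\mathcal O_\Delta\quad\text{on }Y\times Y.\tag{7}$$

## 6. Proof of Theorem C

We have obtained $Y_1$ and $Y_2$. Choose a finite extension $R'$ over which they have flat projective models mapping to the $\mathcal M_i$. Put
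$$Q=R\mathrm{Hom}(E_2,E_1)[n]\in D^b(Y_1\times Y_2).$$
Its rank is $\rho_1\rho_2(A_1\cdot A_2)>0$.

**$Q$ gives an equivalence.** Let $\mathcal C$ be obtained from $\varprojlim(\mathcal C_j\otimes R')$ by inverting $t$ and splitting idempotents. It has Serre functor $[2n]$.

The families define functors $\Phi_i:D^b(Y_i)\to\mathcal C$, with left adjoints $G\mapsto R\mathrm{Hom}(G,E_i)^\vee$. The counit is $\varepsilon$, so $\Phi_i$ is fully faithful by (7). Because the Serre functor is a shift, the image of $\Phi_i$ is an orthogonal direct summand of $\mathcal C$.

The categories $D^b(Y_i)$ are indecomposable, and their images are not orthogonal since $Q\ne0$. So the images coincide. The equivalence $\Phi_2^{-1}\Phi_1$ has kernel $Q$, up to shift.

**$Q$ is a vector bundle.** This is an instance of the perversity phenomenon of [KS], and we give the argument. After enlarging $R'$, the fibre of $Q$ at a closed point is
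$$R\Gamma(G\otimes^L_{\mathcal A'}E)[1/t],\qquad\mathcal A'=\mathcal A\otimes R'.$$
Here $G$ and $E$ are coherent right and left modules, flat over $R'$, supported on fibres of $\pi_2$ and $\pi_1$. Their supports meet in a finite set, so this complex lies in degrees $\le0$.

By Serre duality, its dual is given by the same formula with $E^\vee[n]$ and $G^\vee[n]$. Reduction modulo the uniformizer shows that $\mathcal Ext^i(E,\mathcal A')$ vanishes for $i<n$, and has support of dimension less than $n$ for $i>n$. A nonzero $t$-torsion-free coherent module has coisotropic support [Ga], so these higher sheaves are $t$-torsion. The same holds for $G$.

The dual complex therefore also lies in degrees $\le0$. Every fibre of $Q$ is thus concentrated in degree zero, and $Q$ is locally free. ∎

## 7. Proof of Theorem A

**A degree-reversing correspondence.** Let $F:H^*(Y_1)\to H^*(Y_2)$ be induced by
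$$\mathrm{ch}(Q)\,e^{-c_1(Q)/\mathrm{rk}\,Q}\sqrt{\mathrm{td}_{Y_1\times Y_2}}.$$
This class depends only on $\mathbb P(Q)$. The inverse of $F$ is given by the same formula for $Q^\vee$.

By [Ta, Theorem A and §4], $F$ conjugates the two Lie algebras of Section 1. On $SH$ it is a multiple of $\mathrm{Sym}^n\widetilde F$ for a rational similitude $\widetilde F$.

We argue as in [Ma2]. The class $F[\mathrm{pt}]$ has nonzero rank and no $H^2$-component, so the isotropic vector $\widetilde F(\beta)$ is a multiple of $\alpha$. The same holds for $F^{-1}$. Hence $\widetilde F$ exchanges the lines of $\alpha$ and $\beta$, and restricts to a similitude
$$\psi:H^2(Y_1)\to H^2(Y_2).$$
It changes the sign of the grading operator, so $F(H^i)=H^{4n-i}$ for all $i$.

**Deforming $\mathbb P(Q)$.** Since $Q$ is an equivalence, $\mathrm{Ext}^j(Q,Q)\cong HH^j(Y_1)$. Thus $H^1(\mathcal End_0Q)=0$ and $h^2(\mathcal End_0Q)=h^1(T_{Y_1})$. On $H^1(T_{Y_1})$ this isomorphism is the obstruction map [To].

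The traceless obstruction map $H^1(T_{Y_1})\to H^2(\mathcal End_0Q)$ is injective. Indeed, suppose the obstruction of $\xi$ is the scalar class $a_1\bar\sigma_1+a_2\bar\sigma_2$. Restriction to $\{y\}\times Y_2$ gives $a_2=0$. Then $\xi=a_1\bar\sigma_1$ in $HH^2(Y_1)$, so $\xi=0$. The map is therefore bijective, and the same holds for $Y_2$.

By Kuranishi theory, the locus in $\mathrm{Def}(Y_1)\times\mathrm{Def}(Y_2)$ over which $\mathbb P(Q)$ deforms is the zero set of a holomorphic map to $H^2(\mathcal End_0Q)$. Its differential is the traceless obstruction. So this locus is the graph of a local isomorphism $\mathrm{Def}(Y_1)\cong\mathrm{Def}(Y_2)$.

Along this graph $F$ remains a Hodge class, so $\psi$ remains a Hodge similitude. If $Y_{1,s}$ is projective, then so is $Y_{2,s}$ by the projectivity criterion [Hu1], and $F^{\pm1}$ are algebraic. For $L$ ample on $Y_{2,s}$, the map
$$F^{-1}\circ L^{2n-i}\circ F:H^{4n-i}(Y_{1,s})\to H^i(Y_{1,s})$$
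is an algebraic isomorphism. So $B$ holds for all projective small deformations of $Y_1$.

**Propagation.** Fix a component of the marked moduli space. Its period map is surjective, and the monodromy group $\mathrm{Mon}$ has finite index in $O(\Lambda)$. Two members with the same period are related by a cycle inducing a graded ring isomorphism compatible with the markings [Hu1, Ma1]. Thus $B$ is a $\mathrm{Mon}$-invariant property of projective periods. We have proved it in an open neighbourhood $\Omega$ of the period of $Y_1$.

Let $h\in\Lambda$ have $q(h)>0$. Let $\mathcal D_h$ be the connected domain of periods for which $h$ lies in the positive cone.

Some monodromy translate of $\mathcal D_h$ meets $\Omega$. To see this, take a rational isotropic vector $u$ with $q(u,h)\ne0$, close to a boundary ray of the positive cone of $H^{1,1}(Y_1,\mathbb R)$. For sufficiently divisible $x\in u^\perp$, the Eichler transvection
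$$e(u,x):h\mapsto h-q(h,x)u+q(h,u)x-\tfrac12q(x)q(h,u)u$$
lies in $\mathrm{Mon}$. Since $u^\perp/u$ is indefinite, $q(x)$ can have either sign. The rays of suitable translates $h'$ of $h$ therefore converge to the ray of $u$, and then $\mathcal D_{h'}$ meets $\Omega$.

So $B$ holds on a nonempty open subset of $\mathcal D_h$. Components of relative cycle spaces in Kähler families are proper. Hence, locally on $\mathcal D_h$, the locus where $B$ holds is a countable union of closed analytic subsets. By Baire's theorem and connectedness, it is all of $\mathcal D_h$. Every projective period lies in some $\mathcal D_h$. ∎

## 8. Reflections and the proof of Theorem B

Spread out both constructions over one curve. Identify $H^*(Y_i)$ with $H^*(X)$ through the smooth families of Proposition 5.2, and put $N=NS(X)_{\mathbb Q}$.

By specialization, $\psi$ is a Hodge similitude of $H^2(X)$, so it is a scalar on $T$. Rescale $\widetilde F$ so that $\psi|_T=\mathrm{id}$. Then $\widetilde F$ is an isometry, and $F=\pm\mathrm{Sym}^n\widetilde F$ on $SH$.

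**Proposition 8.1.** *The map $\psi$ is the reflection in one of the two vectors $r_1f_1\pm r_2f_2$.*

*Proof.* Let $\bar f_i=\mathrm{sp}^*f\in H^2(Y_i)$. Specialization is a morphism of mixed Hodge structures, so $\bar f_i\in N$. We first show that $\bar f_i=\pm f_i$.

In the normalized spread-out family $\mathcal M_i$, the nearby fibres together with $M_i^\circ$ form a smooth open set. Resolve singularities outside this set. The canonical class is then represented by an effective divisor disjoint from it, so the relative minimal model program leaves the set unchanged.

The resulting model agrees with the smooth family in codimension one. A relatively ample divisor on it is also relatively ample on the smooth family, since $X$ is round. So the two models are isomorphic. It follows that $\bar f_i$ vanishes on a smooth fibre of $\pi_i$, and hence $\bar f_i=m_if_i$ for some $m_i\in\mathbb Q$.

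The topological $K$-class $\mathrm{sp}^*E_i$ induces a map $\Phi_i^H:H^*(Y_i)\to H^*(X)$. By (7) and the equality of Betti numbers, it is an isometry for the Mukai pairing, with inverse given by the dual kernel. It therefore identifies the lattices of Mukai vectors of topological $K$-classes. By (1), it conjugates multiplication by $m_if_i$ to multiplication by $f_i$. Comparing the divisibility of these two operators on the lattice gives $m_i=\pm1$.

The image of $H^*(X)$ in the cohomology of a smooth Lagrangian fibre is generated by an ample class [SY]. So the image of multiplication by $f_i^n$ is $\mathrm{Sym}^n\langle f_i,\beta\rangle$. It contains
$$p_i:=(\Phi_i^H)^{-1}[\mathrm{pt}]=a_if_i^n+(\text{terms of higher degree}).$$
Choose $z\in H^{2n}(Y_i)$ with $\bar f_i^nz=[\mathrm{pt}]$. Pairing $z$ with $p_i$ shows that $\Phi_i^H(z)$ has rank $\pm a_i$. On the other hand $f_i^n\Phi_i^H(z)=v(E_{i,y})$, whose leading term is $\rho_i[A_i]$. Hence
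$$a_i=\pm\, n!\,r_i^n/d.$$

After multiplying the $p_i$ by exponentials of divisor classes, we have $F(p_1)=\pm p_2$. This multiplication preserves the spaces $\mathrm{Sym}^n\langle f_i,\beta\rangle$ and the coefficients $a_i$.

The planes $\widetilde F\langle f_1,\beta\rangle=\langle\psi f_1,\alpha\rangle$ and $\langle f_2,\beta\rangle$ must therefore meet. So $\psi f_1=sf_2$ for some $s$, and $s^n=\pm a_2/a_1$. Thus $s=\pm r_2/r_1$, and $\psi$ is the reflection in $f_1-sf_2$. ∎

*Proof of Theorem B.* Let $\mathcal G$ consist of those $g\in O(\Lambda_{\mathbb Q})$ which are algebraic for every pair of projective members of the marked component whose periods correspond under $g$. By surjectivity of the period map and Theorem A, this is a group. It contains $\mathrm{Mon}$ and $-1$.

It also contains $\psi$. For a projective pair $(Y_{1,s},Y_{2,s})$, compose $F|_{H^2}$ with the algebraic inverse Lefschetz operator. On the transcendental part this gives a nonzero multiple of $\psi$. Any map between the Néron–Severi parts is algebraic. The propagation argument of Section 7, applied with $\mathrm{Mon}\cap\psi^{-1}\mathrm{Mon}\,\psi$, extends this to all projective pairs.

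By Proposition 8.1, for every rational $s>0$ the group $\mathcal G$ contains the reflection in $f_1+sf_2$ or in $f_1-sf_2$. Squaring products of two such reflections gives all the maps
$$f_1\mapsto s^2f_1,\qquad f_2\mapsto s^{-2}f_2,\qquad \mathrm{id}\text{ on }T.$$
Conjugating the Eichler transvections in $\mathrm{Mon}$ by these maps gives all $e(f_i,x)$ with $x\in T$. By Eichler's theorem, these generate the kernel of the spinor norm on $SO(\Lambda_{\mathbb Q})$. That kernel contains the commutator subgroup of $O(\Lambda_{\mathbb Q})$, so $\mathcal G$ is normal.

We finish with Nikulin's argument. By the Cartan–Dieudonné theorem, $O(\Lambda_{\mathbb Q})$ is generated by reflections. By Witt's theorem, each reflection is conjugate to one in a vector $f_1\pm sf_2$. The product of the two reflections for a given $s$ is $\iota=(-\mathrm{id}_N)\oplus\mathrm{id}_T$. Therefore
$$O(\Lambda_{\mathbb Q})=\mathcal G\cup\mathcal G\iota .$$

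For OG6 and OG10 we have $\pm\mathrm{Mon}=O(\Lambda)$ [MR, On], and $\Lambda$ has a unimodular hyperbolic plane as a summand. The isometry which is $-1$ on that plane and the identity on its complement lies in $\mathcal G$ and is conjugate to $\iota$. Hence $\mathcal G=O(\Lambda_{\mathbb Q})$. ∎
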